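\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CH}{C^1_{\mathrm H}}
\DeclareMathOperator{\spann}{span}
\DeclareMathOperator{\dist}{dist}

\title[The projection theorem in Carnot groups]{The Besicovitch--Federer projection theorem in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

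\begin{abstract}
We determine when the Besicovitch--Federer theorem holds for the vertical projections of Heisenberg groups. For $1\le k<n$, a Borel subset of $\H^n$ of finite $(2n+2-k)$-dimensional measure meets every $\CH$ surface of codimension $k$ in a null set if and only if its projection along almost every horizontal $k$-plane is null. For $k=n$ this is false: we construct an Ahlfors regular, purely unrectifiable set all of whose projections have positive measure. The positive result is proved in Carnot groups of arbitrary step, under an algebraic condition on commuting horizontal vectors. The condition is sharp in all jet groups, and in codimension one it holds in all but finitely many groups of Heisenberg type. Under the same condition we prove that intrinsic Lipschitz graphs with values in a generic horizontal subgroup are rectifiable.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
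\tableofcontents

\section{Introduction}

In the theory of rectifiability that Franchi, Serapioni and Serra Cassano founded for Carnot groups \cite{FSSC01,FSSC03,FSSC07}, smooth submanifolds are replaced by regular level sets of $\CH$ maps into $\R^k$, called co-horizontal surfaces. From the Euclidean point of view these surfaces can be fractals. Kirchheim and Serra Cassano \cite{KSC} found one of Euclidean dimension $5/2$ in $\H^1$. Magnani and Mirmina \cite{MM} recently constructed Euclidean unrectifiable examples of class $C^{1,\alpha}_{\mathrm H}$, for every $\alpha<1$, in every noncommutative Carnot group. Euclidean criteria therefore cannot decide whether a set lies on co-horizontal surfaces, and one needs intrinsic ones.

The classical theory characterizes rectifiability in three ways: by tangents, by densities and by projections. The first two have intrinsic counterparts, due to Mattila, Serapioni and Serra Cassano \cite{MSSC}, Antonelli and Merlo \cite{AM} and Merlo \cite{Merlo}; see the survey \cite{MatSurvey}. The third is the following structure theorem.

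\begin{theorem}[Besicovitch \cite{Bes}, Federer {\cite[3.3.13--3.3.15]{Fed}}]\label{T:BF}
Let $0<h<N$ be integers and let $E\subset\R^N$ be a Borel set of finite $h$-dimensional Hausdorff measure. Then $E$ is purely $h$-unrectifiable if and only if its orthogonal projection onto almost every $h$-plane is null.
\end{theorem}

In a Carnot group $\G$ of homogeneous dimension $Q$, the natural maps for sets of dimension $Q-k$ are the \emph{vertical projections} $\pi_V$. Their fibers are the left cosets of a $k$-dimensional \emph{horizontal subgroup} $V$, that is, of a commutative subspace of the first layer $\g_1$. Their effect on dimension was studied by Balogh, F\"assler, Mattila and Tyson \cite{BFMT}. Hovila \cite{Hov} proved a projection theorem for isotropic projections of $\R^{2n}$, which concerns Euclidean rectifiability. Chousionis, F\"assler and Orponen \cite{CFO} deduced intrinsic rectifiability in $\H^1$ from large vertical projections together with a flatness assumption. To our knowledge, the analogue of Theorem~\ref{T:BF} for vertical projections has been neither proved nor disproved in any noncommutative Carnot group.

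We first say what ``almost every $V$'' means. For $v_1,\dots,v_j\in\g_1$, let $Z(v_1,\dots,v_j)$ be the space of vectors of $\g_1$ that commute with all of them. Choose $v_1,\dots,v_k$ successively, with $v_j$ a standard Gaussian vector of $Z(v_1,\dots,v_{j-1})$. If these vectors are almost surely linearly independent, we denote by $\gamma_k$ the law of their span. Thus $\gamma_1$ is the uniform measure on horizontal directions. In $\H^n$, horizontal subgroups have dimension $k\le n$, and $\gamma_k$ is the $U(n)$-invariant probability measure on them.

Let $\HH^h$ be the Hausdorff measure of a homogeneous distance, and let $|\cdot|$ be Lebesgue measure. We say that \emph{the projection theorem holds in $\G$ in codimension $k$} if every Borel set $E\subset\G$ with $\HH^{Q-k}(E)<\infty$ satisfies the following alternative:
\begin{itemize}
\item if $E$ is purely unrectifiable (Definition~\ref{D:rect}), then $|\pi_V(E)|=0$ for $\gamma_k$-a.e.\ $V$;
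\item otherwise, $|\pi_V(E)|>0$ for $\gamma_k$-a.e.\ $V$.
\end{itemize}
In Heisenberg groups we obtain a complete answer.

\begin{theorem}\label{T:Heis}
Let $1\le k\le n$. The projection theorem holds in $\H^n$ in codimension $k$ if and only if $k<n$.
\end{theorem}

For instance, if $n\ge2$, a Borel subset of $\H^n$ of finite $\HH^{2n+1}$ measure is purely unrectifiable exactly when almost every horizontal line misses it. No lower density bound or flatness is assumed.

The positive half of Theorem~\ref{T:Heis} is a case of a result valid in every step. In the random construction above, the dimensions of $Z(v_1,\dots,v_j)$, $1\le j\le k$, are almost surely constant. We call a $k$-tuple of commuting horizontal vectors \emph{regular} if it has these same dimensions. In particular, a vector $v$ is regular when $\dim Z(v)$ is minimal.

\begin{defn}\label{D:linked}
A \emph{$k$-chain} is a sequence $u_1,\dots,u_N$ spanning $\g_1$, with $N>k$, in which any $k+1$ consecutive vectors commute and are linearly independent, and any $k$ consecutive vectors form a regular tuple. The group $\G$ is \emph{$k$-linked} if it has a $k$-chain.
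\end{defn}

In $\H^n$, the standard basis $X_1,\dots,X_n,Y_1,\dots,Y_n$ is a $k$-chain for every $k<n$.

\begin{theorem}\label{T:main}
The projection theorem holds in codimension $k$ in every $k$-linked Carnot group.
\end{theorem}

Federer's proof does not carry over to this setting. The horizontal subgroups through a point fill only a null set, and vertical projections are not Lipschitz. We start instead from an idea of White \cite{White}, who deduced Theorem~\ref{T:BF} from the planar case by slicing. The cosets of a horizontal subgroup $P$ of dimension $k+1$ are Euclidean spaces, and almost all of them meet $E$ in finite length. By Theorem~\ref{T:BF} with $h=1$, the part of $E$ seen by projections lies on curves inside these cosets.

The main difficulty is to assemble these curves into a surface. They depend only measurably on the coset, so we do not know the distribution of the endpoint of a path that follows several of them. We show that, along a $k$-chain, the \emph{coset} containing the endpoint can be prescribed exactly, because each error is absorbed by the next horizontal subgroup. Paths issuing from two nearby points can then be made to meet, and Whitney's extension theorem applies. The use of nested sets of density points along curves goes back to Stepanov's theorem on approximate partial derivatives \cite[3.1.4]{Fed}; see also Bate and Li \cite{BL}.

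Our second result shows that the projection theorem fails in the critical codimension, even under strong quantitative assumptions.

\begin{theorem}\label{T:counter}
For every $n\ge1$ there are a compact set $E\subset\H^n$, purely unrectifiable in codimension $n$, and $c>0$ such that, for all $y\in E$ and $0<r\le1$,
\begin{enumerate}[label=\textup{(\roman*)}]
\item $c\,r^{n+2}\le\HH^{n+2}(E\cap B(y,r))\le c^{-1}r^{n+2}$;
\item $|\pi_V(E)|\ge c$ for every horizontal subgroup $V$ of dimension $n$;
\item $|\pi_V(E\cap B(y,r))|\ge c\,r^{n+2}$ for all $V$ in some ball of radius $c$ in the space of these subgroups.
\end{enumerate}
Moreover, let $\Theta\colon\G\to\H^n$ be a surjective graded homomorphism. Then $\G$ contains a compact set $K$, purely unrectifiable in codimension $n$, such that $\HH^{Q-n}(K)<\infty$ and $|\pi_V(K)|>0$ for every $n$-dimensional horizontal subgroup $V$ on which $\Theta$ is injective.
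\end{theorem}

By (i) and (iii), the analogue of Orponen's theorem \cite{Orp}, that plenty of big projections imply big pieces of Lipschitz graphs, also fails in $\H^1$. The construction cuts a vertical plane into tilted stripes and moves every other stripe to a parallel plane. With the right tilt, a horizontal plane that passes through one of the gaps always hits a displaced stripe. The operation can thus be repeated at infinitely many scales with summable losses.

The two theorems also give a complete answer in the jet groups $J^l(\R^n)$, see \cite{War}. These have step $l+1$, and include $\H^n=J^1(\R^n)$ and the Engel group $J^2(\R)$.

\begin{cor}\label{C:examples}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $l\ge1$ and $1\le k\le n$. The projection theorem holds in $J^l(\R^n)$ in codimension $k$ if and only if $k<n$.
\item In codimension one, it holds in every group of Heisenberg type with $\dim\g_1>2\dim\g_2$. It fails in every noncommutative Carnot group that is free or has rank at most three.
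\end{enumerate}
\end{cor}

Another consequence concerns the intrinsic Lipschitz graphs of \cite{FS}. Vittone \cite{Vit} proved that they are rectifiable in Heisenberg groups. In other groups, graphs of higher codimension can be nowhere differentiable \cite{JNV21}.

\begin{cor}\label{C:Lip}
Let $\G$ be $k$-linked and let $V$ belong to the support of $\gamma_k$. Then every intrinsic Lipschitz graph with values in $V$ is rectifiable in codimension $k$.
\end{cor}

Our results do not classify all Carnot groups. Some groups are not $1$-linked and have no quotient isomorphic to $\H^1$, for instance the complex and quaternionic Heisenberg groups of rank four. We do not know whether the projection theorem holds there in codimension one.

\section{Preliminaries}

We identify $\G$ with its stratified Lie algebra $\g_1\oplus\cdots\oplus\g_s$ through the exponential map, so that $uv=u+v$ when $u$ and $v$ commute. We fix a scalar product that makes the layers orthogonal, and write $x^1$ for the component of $x$ in $\g_1$. Then $(xy)^1=x^1+y^1$. The dilations are $\delta_r$, the homogeneous distance is $d$, and $\|x\|=d(0,x)$. Balls $B(x,r)$ are closed. Lebesgue measure on $\G$ is invariant under left and right translations, and $|B(x,r)|=r^Q|B(0,1)|$. Euclidean Hausdorff measure on $\g_1$ is denoted by $\HH^h_{\mathrm e}$.

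A continuous map $f\colon\Omega\to\R^k$, with $\Omega\subset\G$ open, is of class $\CH$ if its derivatives along horizontal left-invariant vector fields exist and are continuous. They define a linear map $\nabla_{\mathrm H}f(x)\colon\g_1\to\R^k$, and
\begin{equation}\label{E:strict}
f(y)-f(z)-\nabla_{\mathrm H}f(x)(y^1-z^1)=o(d(y,z))\qquad\text{as }y,z\to x;
\end{equation}
see \cite[Section 2.3]{JNV22}.

\begin{defn}\label{D:rect}
A \emph{co-horizontal surface of codimension $k$} is a set $S$ that, near each of its points, is the zero set of a $\CH$ map $f$ into $\R^k$ with $\nabla_{\mathrm H}f$ onto. A set $E$ is \emph{rectifiable in codimension $k$} if countably many such surfaces cover $\HH^{Q-k}$-almost all of it. It is \emph{purely unrectifiable in codimension $k$} if $\HH^{Q-k}(E\cap S)=0$ for every such $S$.
\end{defn}

We use the following case of Whitney's extension theorem, which holds in every Carnot group.

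\begin{theorem}[{\cite[Theorem 5.2]{FSSC03}}]\label{T:Whitney}
Let $F\subset\G$ be compact and let $\xi_x\colon\g_1\to\R^k$ be linear maps depending continuously on $x\in F$. Suppose that $\xi_x(y^1-x^1)=o(d(x,y))$ uniformly for $x,y\in F$. Then there is $f\in\CH(\G,\R^k)$ with $f(x)=0$ and $\nabla_{\mathrm H}f(x)=\xi_x$ for all $x\in F$.
\end{theorem}

We also need the main step in the proof of Chow's theorem, see \cite[Section 3.2]{ABB}.

\begin{lemma}\label{L:Chow}
Suppose that $e_1,\dots,e_m$ generate the Lie algebra of a connected Lie group of dimension $b$. There are indices $i_1,\dots,i_b$ such that $t\mapsto\exp(t_1e_{i_1})\cdots\exp(t_be_{i_b})$ is a local diffeomorphism at some point of $\R^b$. In particular, the subgroups $\exp(\R e_i)$ generate the group.
\end{lemma}

Let $V$ be a horizontal subgroup. Its orthogonal complement $V^\perp$ in $\G$ is a normal subgroup, and $(w,v)\mapsto wv$ is a measure preserving diffeomorphism of $V^\perp\times V$ onto $\G$. The vertical projection is $\pi_V(wv)=w$. Although it is not Lipschitz, it satisfies an Eilenberg inequality.

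\begin{lemma}\label{L:Eil}
Let $V$ be a horizontal subgroup of dimension $j\in\{k,k+1\}$. There is a constant $C$, independent of $V$, such that
\begin{equation}\label{E:ball}
C^{-1}r^{Q-j}\le|\pi_V(B(x,r))|\le Cr^{Q-j}
\end{equation}
and, for every $A\subset\G$,
\begin{equation}\label{E:Eil}
\int^*_{V^\perp}\HH^{j-k}_{\mathrm e}(\{v\in V:wv\in A\})\,dw\le C\,\HH^{Q-k}(A).
\end{equation}
In particular, $|\pi_V(A)|\le C\,\HH^{Q-k}(A)$ when $j=k$.
\end{lemma}

\begin{proof}
Every coset $wV$ meets $B(x,r)$ in measure at most $Cr^j$. If it meets $B(x,r)$, then it meets $B(x,2r)$ in measure at least $C^{-1}r^j$. So \eqref{E:ball} follows from Fubini's theorem. Next, cover $A$ by balls $B_i$ of radii $r_i<\eps$ with $\sum r_i^{Q-k}\le C\HH^{Q-k}(A)+\eps$. By \eqref{E:ball}, the function $\phi_\eps=\sum r_i^{j-k}\mathbf 1_{\pi_V(B_i)}$ has integral at most $C\sum r_i^{Q-k}$. The integrand in \eqref{E:Eil} is at most $C\liminf_i\phi_{1/i}$, and Fatou's lemma concludes the proof.
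\end{proof}

For $A\subset\G$, let $\Sigma(A)$ be the closure of $\{\delta_{1/d(x,y)}(x^{-1}y):x,y\in A,\ x\ne y\}$. The cone condition of \cite{FS}, which defines intrinsic Lipschitz graphs with values in $V$, says exactly that $\Sigma(A)\cap V=\emptyset$.

\begin{lemma}\label{L:cone}
If $A$ is compact, $\dim V=k$ and $\Sigma(A)\cap V=\emptyset$, then $\HH^{Q-k}(A)\le C|\pi_V(A)|$ for some $C<\infty$.
\end{lemma}

\begin{proof}
Since $\Sigma(A)$ is compact, there is $c\in(0,1)$ such that $a^{-1}zb\notin V$ whenever $z\in\Sigma(A)$ and $\|a\|,\|b\|\le c$. Hence, if $\{x_i\}$ is a maximal $r$-separated subset of $A$, the sets $\pi_V(B(x_i,cr))$ are disjoint. By \eqref{E:ball}, there are at most $Cr^{k-Q}|\pi_V(A_r)|$ points $x_i$, where $A_r$ is the closed $r$-neighborhood of $A$. The balls $B(x_i,r)$ cover $A$, and the compact sets $\pi_V(A_r)$ decrease to $\pi_V(A)$ as $r\to0$.
\end{proof}

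\section{Generic chains of horizontal subgroups}

A \emph{flag} is a pair $(V,P)$ of horizontal subgroups with $V\subset P$, $\dim V=k$ and $\dim P=k+1$. A Borel set $\mathcal B$ of flags is \emph{thin} if, for every $P$, the hyperplanes $V\subset P$ with $(V,P)\in\mathcal B$ form a null set. A \emph{gallery} is a sequence
\[
V_0\subset P_1\supset V_1\subset P_2\supset\cdots\subset P_N\supset V_N
\]
in which all pairs $(V_{j-1},P_j)$ and $(V_j,P_j)$ are flags. It is \emph{spanning} if $P_1+\cdots+P_N=\g_1$. The aim of this section is the following.

\begin{prop}\label{P:gallery}
Let $\G$ be $k$-linked and let $\mathcal B$ be thin. Then $\gamma_k$ is defined, and $\gamma_k$-a.e.\ $V$ is the first term of a spanning gallery with no flag in $\mathcal B$.
\end{prop}

Given $g_1,g_2,\ldots\in\g_1$, define $v_j$ recursively as the orthogonal projection of $g_j$ onto $Z(v_{j-k},\dots,v_{j-1})$, omitting nonpositive indices. Any $k+1$ consecutive $v_j$ commute. If any $k+1$ consecutive $g_j$ commute, then $v_j=g_j$. We take the $g_j$ to be independent standard Gaussian vectors, so that $v_1,\dots,v_k$ are the random vectors of the introduction.

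On matrices of a fixed rank, the orthogonal projection onto the kernel is a rational function of the entries, without poles. We can therefore define nonempty Zariski open sets $U_j\subset\g_1^j$, $1\le j\le k$, by induction. The vectors $v_1,\dots,v_j$ are rational without poles on $U_{j-1}\times\g_1$, and $U_j$ is the subset on which $\dim Z(v_1,\dots,v_j)$ is minimal. A nonempty Zariski open set has full measure, so these dimensions are almost surely constant. A commuting $k$-tuple is regular if and only if it belongs to $U_k$.

\begin{lemma}\label{L:chain}
If $\G$ has a $k$-chain $u_1,\dots,u_N$, then $v_1,\dots,v_N$ is almost surely a $k$-chain.
\end{lemma}

\begin{proof}
For $k\le i\le N$, let $\Omega_i$ be the set of $g\in\g_1^N$ for which any $k$ consecutive vectors among $v_1,\dots,v_i$ form a regular tuple. We claim that $\Omega_i$ is Zariski open and that $v_1,\dots,v_i$ are rational without poles on it. This is true for $i=k$. If it is true for $i$, then $v_{i+1}$ is rational without poles on $\Omega_i$, since it is a projection onto a kernel of constant dimension. The set $\Omega_{i+1}$ is defined in $\Omega_i$ by the condition $(v_{i-k+2},\dots,v_{i+1})\in U_k$, which proves the claim. Linear independence and spanning are Zariski open conditions as well. So the set of $g$ that produce a $k$-chain is Zariski open, and it contains $(u_1,\dots,u_N)$.
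\end{proof}

Let $\sigma$ be the law of $(v_1,\dots,v_{k+1})$. The group $GL_{k+1}(\R)$ acts on $(k+1)$-tuples by taking linear combinations, and it preserves the set $\mathcal C$ of commuting tuples.

\begin{lemma}\label{L:quasi}
Every $a\in GL_{k+1}(\R)$ preserves the null sets of $\sigma$. For every $i$, the law of $(v_i,\dots,v_{i+k})$ is absolutely continuous with respect to $\sigma$.
\end{lemma}

\begin{proof}
The set $\mathcal F=\mathcal C\cap(U_k\times\g_1)$ is open in $\mathcal C$. It is built by alternately forming a smooth vector bundle, with fiber $Z(v_1,\dots,v_j)$, and passing to an open subset. Hence it is an embedded submanifold, and $\sigma$ is equivalent to its volume measure.

For $v\in\mathcal F$, the set of $a$ with $av\in\mathcal F$ is Zariski open and contains the identity. By Fubini's theorem, almost every $a$ satisfies $\sigma(\mathcal F\cap a^{-1}\mathcal F)=1$. Such an $a$ maps $\mathcal F\cap a^{-1}\mathcal F$ diffeomorphically onto an open subset of $\mathcal F$, so $a_\#\sigma\ll\sigma$. Every element of the group is a product of two elements of a given set of full measure. Thus $a_\#\sigma\ll\sigma$ for all $a$, which is the first assertion.

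Suppose that the second assertion holds for $i$. Applying a cyclic permutation, we see that the law of $(v_{i+1},\dots,v_{i+k})$ is absolutely continuous with respect to that of $(v_1,\dots,v_k)$. In both cases the next vector is drawn by the same rule, so the assertion holds for $i+1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:gallery}]
By Lemma~\ref{L:chain}, the spaces $V_j=\spann(v_{j+1},\dots,v_{j+k})$ and $P_j=V_{j-1}+V_j$ almost surely form a spanning gallery, and $V_0$ has law $\gamma_k$. Let $\mathcal N$ be the set of linearly independent tuples $(u_1,\dots,u_{k+1})\in\mathcal C$ with
\[
\big(\spann(u_1,\dots,u_k),\ \spann(u_1,\dots,u_{k+1})\big)\in\mathcal B.
\]
Since $\mathcal B$ is thin, $\{a:au\in\mathcal N\}$ is null for every $u\in\mathcal C$. By Fubini's theorem, $\sigma(a^{-1}\mathcal N)=0$ for some $a$, and by Lemma~\ref{L:quasi} this holds for all $a$. We use it for the identity and for a cyclic permutation. The second assertion of Lemma~\ref{L:quasi} then shows that, almost surely, neither $(V_{j-1},P_j)$ nor $(V_j,P_j)$ belongs to $\mathcal B$.
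\end{proof}

\section{Rectifiability from horizontal slices}

Fix a compact set $E\subset\G$ with $\HH^{Q-k}(E)<\infty$. For horizontal subgroups $V$ and $P$ of dimensions $k$ and $k+1$, and for Borel sets $A\subset E$, let
\[
\mu_V(A)=\int_{V^\perp}\#(A\cap wV)\,dw,\qquad
\mu_P(A)=\int_{P^\perp}\HH^1_{\mathrm e}(\{p\in P:wp\in A\})\,dw.
\]
By \eqref{E:Eil}, both measures are bounded by a multiple of $\HH^{Q-k}\llcorner E$.

Let $E_P$ be the set of $x\in E$ such that the slice $S_x=\{p\in P:xp\in E\}$ has finite length and $\HH^1_{\mathrm e}\llcorner(r^{-1}S_x)$ converges weakly, as $r\to0$, to length measure on a line $T_P(x)\subset P$. In a slice of finite length, the points of $E_P$ form a $1$-rectifiable set with approximate tangent $T_P$, and the other points form a purely $1$-unrectifiable set \cite[Theorem 2.83]{AFP}.

These objects depend measurably on all their parameters. Indeed, for compact $K\subset\g_1$, the function $(x,P)\mapsto\HH^1_{\mathrm e}(S_x\cap K)$ is an increasing limit of upper semicontinuous functions, as one sees by using open covers. So $\HH^1_{\mathrm e}\llcorner S_x$ is a Borel function of $(x,P)$ where it is finite, and the same holds for counting measure on $E\cap xV$. It follows that $\{(x,P):x\in E_P\}$ and $T_P(x)$ are Borel. It also follows that integrals of nonnegative Borel functions of $(x,V,P)$ against $\mu_V$ or $\mu_P$ are Borel in $(V,P)$.

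We call a flag $(V,P)$ \emph{good} if
\[
\mu_V(E\setminus E_P)=0\qquad\text{and}\qquad\mu_P(\{x\in E_P:T_P(x)\subset V\})=0.
\]

\begin{lemma}\label{L:good}
The flags that are not good form a thin set. A good flag $(V,P)$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The measures $\mu_V$ and $\mu_P\llcorner E_P$ have the same null sets.
\item Let $\ell$ be a linear form on $P$ with kernel $V$, and let $\tau(x)\in T_P(x)$ satisfy $\ell(\tau(x))=1$. If $F\subset E$ is compact, then for $\mu_V$-a.e.\ $x\in F$ and every $\eta>0$,
\begin{equation}\label{E:density}
\lim_{r\to0}\frac1r\,\Big|[-r,r]\setminus\big\{\ell(q):q\in P,\ xq\in F,\ |q-\ell(q)\tau(x)|\le\eta r\big\}\Big|=0.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e$ be a unit normal to $V$ in $P$. The map $(w,t)\mapsto w\,(te)$ from $P^\perp\times\R$ to $V^\perp$ is a measure preserving bijection, so
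\begin{equation}\label{E:Fubini}
\mu_V(A)=\int_{P^\perp}\int_\R\#\{p\in P:wp\in A,\ \langle p,e\rangle=t\}\,dt\,dw.
\end{equation}
Fix $P$ and take $A=E\setminus E_P$. For a.e.\ $w$ the slice has finite length, and then the inner integral vanishes for a.e.\ $e$, by Theorem~\ref{T:BF} with $h=1$. Also, for each $x\in E_P$, the line $T_P(x)$ lies in almost no hyperplane of $P$. By Fubini's theorem, $(V,P)$ is good for a.e.\ $V\subset P$.

If $(V,P)$ is good, then \eqref{E:Fubini} and the area formula for $1$-rectifiable sets give
\[
\mu_V=|\langle\tau/|\tau|,e\rangle|\ \mu_P\llcorner E_P.
\]
The density is positive almost everywhere, which proves (i).

In a slice of finite length, almost every point $x$ of $F\cap E_P$ lies on a $C^1$ arc of the coset that is tangent to $T_P(x)$ and in which $F$ has density one at $x$. If $T_P(x)\not\subset V$, we can parametrize the arc by $\ell$, and \eqref{E:density} follows. The expression in \eqref{E:density} is Borel in $x$, and it suffices to test it for dyadic $r$ and $\eta$. Integrating over the slices and using (i), we obtain (ii).
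\end{proof}

The next theorem is the core of the proof. It holds in every Carnot group.

\begin{theorem}\label{T:slices}
Suppose that $|\pi_V(E)|>0$ and that $V$ is the first term of a spanning gallery all of whose flags are good. Then $\HH^{Q-k}(E\cap S)>0$ for some co-horizontal surface $S$ of codimension $k$.
\end{theor}

\begin{proof}
\emph{Step 1: a closed gallery.} By walking back and forth along the given gallery, we obtain galleries $V_0,P_1,\dots,P_N,V_N$ with $V_0=V_N=V$ and with good flags. Consider
\[
\Phi\colon P_1\times\cdots\times P_N\to\G,\qquad\Phi(p_1,\dots,p_N)=p_1\cdots p_N.
\]
Apply Lemma~\ref{L:Chow} to a basis of $\g_1$ taken from $\bigcup P_j$, and follow the resulting word with its inverse at the distinguished point. If we walk long enough, the letters of this longer word can be placed, in order, in distinct factors $P_j$. Thus we can fix the gallery so that $\Phi$ is a submersion at some point of $\Phi^{-1}(0)$. Since $\Phi(rp)=\delta_r\Phi(p)$, there are $c_0>0$ and a product $D=D_1\times\cdots\times D_N$ of closed Euclidean balls $D_j\subset P_j$, centered at $0$, such that
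\begin{equation}\label{E:submersion}
|D\cap\Phi^{-1}(A)|\ge c_0|A|\qquad\text{for every Borel set }A\subset B(0,1).
\end{equation}

\emph{Step 2: nested compact sets.} Let $\nu=\mu_V$, which is not zero. By Lemma~\ref{L:good}(i), all the measures $\mu_{V_j}$ have the same null sets as $\nu$. Let $\ell_j$ and $\tau_j$ be associated with the flag $(V_j,P_j)$ as in Lemma~\ref{L:good}(ii).

Almost every coset of $V$ meets $E$ in a finite set. So for some $\rho>0$, the Borel set of points $x$ with $E\cap xV\cap B(x,\rho)=\{x\}$ has positive $\nu$ measure. By Lusin's theorem it contains a compact set $F_0$, of diameter less than $\rho$ and with $\nu(F_0)>0$, on which all $\tau_j$ are defined and continuous. In particular,
\begin{equation}\label{E:inj}
\text{every coset of $V$ contains at most one point of $F_0$.}
\end{equation}
By Lemma~\ref{L:good}(ii) and Egorov's theorem, there are compact sets $F_0\supset F_1\supset\cdots$, with $\nu(F_i\setminus F_{i+1})\le2^{-i-2}\nu(F_0)$, that have the following property.

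\begin{enumerate}[label=($*$)]
\item Given $i$ and $\eta>0$, if $r$ is small enough, then for all $x\in F_{i+1}$, all $j$, and all $t\in[-r,r]$ outside a set of length at most $\eta r$, there is $q\in P_j$ with
\[
xq\in F_i,\qquad\ell_j(q)=t,\qquad|q-t\tau_j(x)|\le\eta r.
\]
\end{enumerate}

The compact set $F=\bigcap F_i$ has $\nu(F)>0$. For $x\in F_0$, put
\[
H(x)=\spann(\tau_1(x),\dots,\tau_N(x)).
\]
Since $V_{j-1}\subset P_j=\R\tau_j(x)+V_j$ and $V_N=V$, downward induction shows that $H(x)+V$ contains every $P_j$. Hence
\begin{equation}\label{E:span}
H(x)+V=\g_1.
\end{equation}

\emph{Step 3: most nearby cosets can be reached.} We claim that there is a constant $C_0$ with the following property.

\begin{enumerate}[label=($**$)]
\item Given $\eps>0$, if $r$ is small enough, then for all $x\in F_N$ and all $g\in B(x,r)$ outside a set of measure at most $\eps r^Q$, there is $x'\in F_0\cap gV$ with
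\[
d(x,x')\le C_0r\qquad\text{and}\qquad\dist\big((x')^1-x^1,H(x)\big)\le\eps r.
\]
\end{enumerate}

Fix $\eta\in(0,1)$. The constants $C$ below do not depend on $\eta$, $r$ or $x$. Given $p_i\in rD_i$, write $g_i=xp_1\cdots p_i$. Let $\Lambda_j$ be the set of $(p_1,\dots,p_j)\in rD_1\times\cdots\times rD_j$ for which there are $q_i\in P_i$ such that the points $x_0=x$ and $x_i=x_{i-1}q_i$ satisfy
\begin{equation}\label{E:path}
x_i\in F_{N-i}\cap g_iV_i,\qquad|q_i-\ell_i(q_i)\tau_i(x_{i-1})|\le\eta r\qquad(1\le i\le j).
\end{equation}
Write $x_i=g_iv_i$ with $v_i\in V_i$, where $g_0=x$ and $v_0=0$. The vectors $v_{i-1}$, $p_i$ and $q_i$ all lie in the commutative group $P_i$. Therefore
\[
x_{i-1}q_i=g_i\,(v_{i-1}+q_i-p_i),
\]
and this point belongs to $g_iV_i$ if and only if
\begin{equation}\label{E:one}
\ell_i(q_i)=\ell_i(p_i)-\ell_i(v_{i-1}).
\end{equation}
By induction, \eqref{E:path} and \eqref{E:one} imply $|q_i|,|v_i|\le Cr$. In particular, $\Lambda_j$ is compact.

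Take $(p_1,\dots,p_{j-1})\in\Lambda_{j-1}$, together with points $x_1,\dots,x_{j-1}$ as in \eqref{E:path}. If $p_j$ is uniformly distributed in $rD_j$, then $\ell_j(p_j)-\ell_j(v_{j-1})$ lies in $[-Cr,Cr]$ and has density at most $C/r$. We apply $(*)$ at $x_{j-1}\in F_{N-j+1}$, with radius $Cr$ and with a small multiple of $\eta$. It shows that $(p_1,\dots,p_j)\in\Lambda_j$ for all $p_j$ outside a fraction $\eta$ of $rD_j$, provided $r$ is small. By Fubini's theorem,
\[
|\Lambda_N|\ge(1-\eta)^N|rD|.
\]
By \eqref{E:submersion} and scaling, $|B(x,r)\setminus x\Phi(\Lambda_N)|\le C\eta r^Q$. For $g\in x\Phi(\Lambda_N)$ we take $x'=x_N$. Then $x'\in F_0\cap gV$, $d(x,x')\le Cr$ and $(x')^1-x^1=\sum q_i$. By \eqref{E:path} and the uniform continuity of the $\tau_i$, this sum is within $C\eta r$ of $H(x)$ when $r$ is small. Choosing $\eta$ small proves $(**)$.

\emph{Step 4: $H(x)\cap V=\{0\}$ for $x\in F$.} Otherwise there is $v\in H(x)\cap V$ with $\|v\|=2C_0+1$. Lemma~\ref{L:Chow}, applied to the Lie algebra generated by the $\tau_j(x)$, gives
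\[
v=\big(t_1\tau_{j_1}(x)\big)\cdots\big(t_L\tau_{j_L}(x)\big).
\]
Starting from $x\in F_{N+L}$, we apply $(*)$ $L$ times. As the $\tau_j$ are continuous, we obtain points $y_r=xq_1\cdots q_L\in F_N$ with $q_i/r\to t_i\tau_{j_i}(x)$ as $r\to0$. Thus $d(y_r,x\delta_rv)=o(r)$.

The set $O=\{a\in B(0,1):\|v^{-1}av\|<1/2\}$ is a neighborhood of $0$. For $a\in O$ and small $r$, the points
\[
g=x\,\delta_ra\in B(x,r)\qquad\text{and}\qquad g\,\delta_rv=x\,\delta_r(v)\,\delta_r(v^{-1}av)\in B(y_r,r)
\]
lie in the same coset of $V$. Apply $(**)$ at $x$ and at $y_r$, with $2\eps<|O|$. Since translations preserve measure, there is $a\in O$ for which neither point is exceptional. By \eqref{E:inj}, the two points of $F_0$ given by $(**)$ coincide. Hence $d(x,y_r)\le2C_0r$, which contradicts $d(x,y_r)/r\to2C_0+1$.

\emph{Step 5: extension.} By \eqref{E:span} and Step 4, $\g_1=H(x)\oplus V$ for $x\in F$. The space $H(x)$ has constant dimension and is spanned by continuous vectors. So the projection $\xi_x\colon\g_1\to V\cong\R^k$ with kernel $H(x)$ is continuous on $F$.

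Let $\eps>0$ be small, and let $x,y\in F$ be distinct points with $r=2d(x,y)$ small enough for $(**)$. Both $B(x,r)$ and $B(y,r)$ contain $B(x,r/2)$, so some $g$ in this ball is exceptional for neither $x$ nor $y$. By \eqref{E:inj}, $(**)$ gives the same point $z\in F_0$ for $x$ and for $y$. Therefore
\begin{align*}
|\xi_x(y^1-x^1)|&\le|\xi_x(z^1-x^1)|+|\xi_y(z^1-y^1)|+|\xi_x-\xi_y|\,|z^1-y^1|\\
&\le C\big(\eps+|\xi_x-\xi_y|\big)\,d(x,y).
\end{align*}
Theorem~\ref{T:Whitney} now provides $f\in\CH(\G,\R^k)$ with $f=0$ and $\nabla_{\mathrm H}f=\xi$ on $F$. The zeros of $f$ at which $\nabla_{\mathrm H}f$ is onto form a co-horizontal surface that contains $F$. Finally, $\nu(F)>0$ implies $\HH^{Q-k}(F)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
A Borel set of finite measure is the union of countably many compact sets and a null set. By Lemma~\ref{L:Eil}, all projections of the null set are null. So we may assume that $E$ is compact. Then $V\mapsto|\pi_V(E)|$ is upper semicontinuous.

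Suppose that $|\pi_V(E)|>0$ on a set of positive $\gamma_k$ measure. By Proposition~\ref{P:gallery} and Lemma~\ref{L:good}, one of these $V$ satisfies the hypotheses of Theorem~\ref{T:slices}. So $E$ is not purely unrectifiable.

Conversely, suppose that a compact set $K\subset E$ of positive measure lies on a co-horizontal surface. Take $x$ in the support of $\HH^{Q-k}\llcorner K$, let $f$ define the surface near $x$, and put $L=\nabla_{\mathrm H}f(x)$. Every $P$ of dimension $k+1$ contains a nonzero vector of $\ker L$, so the flags with $L(V)\ne L(P)$ form a thin set. Along a gallery that avoids them, $L(V_0)=L(P_1)=L(V_1)=\cdots$. By Proposition~\ref{P:gallery}, $\gamma_k$-a.e.\ $V$ satisfies $L(V)=L(\g_1)=\R^k$, so that $L$ is injective on $V$.

By \eqref{E:strict}, the supremum of $|Lz^1|$ over $z\in\Sigma(K\cap B(x,r))$ tends to $0$ with $r$. Hence, for each such $V$, we have $\Sigma(K\cap B(x,r))\cap V=\emptyset$ when $r$ is small. Lemma~\ref{L:cone} gives $|\pi_V(E)|>0$.
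\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Lip}]
The cone condition passes to closures, so it suffices to consider a compact set $A$ with $\Sigma(A)\cap V=\emptyset$. Then $\Sigma(A)\cap V'=\emptyset$ for all $V'$ in a neighborhood of $V$, which has positive $\gamma_k$ measure. By Lemma~\ref{L:cone}, $\HH^{Q-k}(A)<\infty$, and every compact subset of $A$ of positive measure has positive projection along all these $V'$. By Theorem~\ref{T:main}, no such subset is purely unrectifiable. Hence a rectifiable Borel subset of $A$ of maximal measure has full measure in $A$.
\end{proof}

\section{Unrectifiable sets with large projections}

In this section we prove Theorem~\ref{T:counter}. We put $h=n+2$ and represent $\H^n$ as $\R^n\times\R^n\times\R$, with
\[
(x,p,z)(x',p',z')=(x+x',\,p+p',\,z+z'+p\cdot x').
\]
For a symmetric matrix $M$, the set $V_M=\{(x,Mx,\tfrac12x\cdot Mx):x\in\R^n\}$ is a horizontal subgroup. Its left cosets are the sets
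\begin{equation}\label{E:jet}
\{(x,\nabla\varphi(x),\varphi(x)):x\in\R^n\},
\end{equation}
where $\varphi$ is a quadratic polynomial with Hessian $M$. The matrices $M$ form a chart of the manifold of $n$-dimensional horizontal subgroups. We always assume $|M|\le1$.

Consider the \emph{sheets} $W_t=\{x=te_1\}$, with coordinates $(p,z)$ and Lebesgue measure. On each sheet, $d$ is comparable to $|p-p'|+|z-z'|^{1/2}$. A \emph{disc} is a ball of a sheet for the distance $d$. Let $\Pi_M(y)$ be the point where $yV_M$ meets $W_0$. The restriction of $\Pi_M$ to $W_t$ is
\[
(p,z)\mapsto\big(p-tMe_1,\ z-tp_1+\tfrac12t^2M_{11}\big),
\]
which preserves measure. By Fubini's theorem, $|\pi_{V_M}(A)|=\det(I+M^2)^{-1/2}|\Pi_M(A)|$ for the standard scalar product, so we can work with $\Pi_M$.

\subsection{Splitting a sheet}

Fix $t\in\R$ and $\rho>0$. For $i\in\Z$ and $a\in\Z^n$, consider the conditions
\[
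z+(-1)^i\tfrac\rho2p_1\in\rho^2[i,i+1],\qquad z\in\rho^2[a_1,a_1+1],\qquad p_l\in\rho[a_l,a_l+1]\quad(2\le l\le n).
\]
If $i$ is even, we let them define a subset of $W_t$, called an \emph{even cell}. If $i$ is odd, we let them define a subset of $W_{t+\rho}$, called an \emph{odd cell}. These are the cells of size $\rho$ over $W_t$.

A cell $R$ has measure $2\rho^h$ and diameter at most $C\rho$. The shear $p_1\mapsto p_1\pm2z/\rho$ takes it to a coordinate box, and is uniformly bi-Lipschitz on discs of radius $C\rho$. Hence:
\begin{enumerate}[label=(\alph*)]
\item the points of $R$ within distance $\lambda\rho$ of the rest of its sheet form a set of measure at most $C\lambda\rho^h$;
\item if $y\in R$ and $0<r\le\rho$, then $R\cap B(y,r)$ contains a disc of radius $cr$.
\end{enumerate}

The \emph{footprint} of an even cell is the cell itself. The footprint of an odd cell is its image under right translation by $(-\rho e_1,0,0)$, that is, under
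\[
(x,p,z)\mapsto(x-\rho e_1,\,p,\,z-\rho p_1).
\]
A cell and its footprint have the same image under $\Pi_0$, and their union has diameter at most $C\rho$. For each $i$, the footprints of the cells with index $i$ tile the stripe $\{z+\frac\rho2p_1\in\rho^2[i,i+1]\}$ of $W_t$. So all the footprints together tile $W_t$.

\begin{lemma}\label{L:split}
Every coset $yV_M$ with $y\in W_t$ meets a cell of size $\rho$ over $W_t$ whose footprint lies in $B(y,C\rho)$.
\end{lemma}

\begin{proof}
Write the coset as in \eqref{E:jet}, and let $y'$ be its point in $W_{t+\rho}$. Then $d(y,y')\le C\rho$. Since $\varphi$ is quadratic,
\[
\varphi(te_1)+\tfrac\rho2\,\partial_1\varphi(te_1)=\varphi((t+\rho)e_1)-\tfrac\rho2\,\partial_1\varphi((t+\rho)e_1).
\]
Choose $i$ so that this number lies in $\rho^2[i,i+1]$. If $i$ is even, then $y$ lies in an even cell. If $i$ is odd, then $y'$ lies in an odd cell.
\end{proof}

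\subsection{Iteration}

Let $\eps>0$ be small; the constants $c$ and $C$ will not depend on it. Put $\rho_0=1$ and $\rho_{j+1}=\eps2^{-j}\rho_j$. Fix one cell $R_0$ of size $1$, and call it generation $0$. If $R\subset W_t$ has generation $j$, its \emph{children} are the cells of size $\rho_{j+1}$ over $W_t$ whose footprints lie in $R$. By (b), every cell has children. By induction, the cells of a given generation have essentially disjoint images under $\Pi_0$, and $R$ has at most $(\rho_j/\rho_i)^h$ descendants of generation $i\ge j$.

Let $E(R)$ be the set of limits of sequences $y_i\in R_i$, where $R_j=R$ and each $R_{i+1}$ is a child of $R_i$. It is compact, being a continuous image of the space of such sequences of cells. By (b),
\begin{equation}\label{E:Hausd}
\text{the Hausdorff distance between $R$ and $E(R)$ is at most $C\rho_{j+1}$.}
\end{equation}
Put $E_0=E(R_0)$.

\begin{lemma}\label{L:shadow}
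For $y\in E_0$ and $0<r\le1$,
\[
\HH^h(E_0\cap B(y,r))\le Cr^h\qquad\text{and}\qquad|\Pi_M(E_0\cap B(y,r))|\ge cr^h.
\]
\end{lemma}

\begin{proof}
By \eqref{E:ball} and the disjointness of their images, at most $C(r/\rho_i)^h$ cells of generation $i$ lie in $B(y,2r)$. For large $i$, the corresponding sets $E(R)$ cover $E_0\cap B(y,r)$, and they have diameter at most $C\rho_i$. This proves the first inequality.

By Lemma~\ref{L:split} and (a), the cosets of $V_M$ that meet a given cell of generation $i$, but none of its children, have measure at most $C\eps2^{-i}\rho_i^h$. Here we measure cosets by their trace on $W_0$. A coset that meets every cell in an infinite line of descendants of $R$ also meets $E(R)$. Summing over $R$ and its descendants, we get, for $R$ of generation $j$,
\begin{equation}\label{E:loss}
|\Pi_M(R)\setminus\Pi_M(E(R))|\le\sum_{i\ge j}(\rho_j/\rho_i)^h\,C\eps2^{-i}\rho_i^h\le C\eps\rho_j^h.
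\end{equation}

It suffices to show that $|\Pi_M(E_0\cap B(y,Cr))|\ge cr^h$ when $\rho_{j+1}<r\le\rho_j$. Let $C_1$ be a large constant, independent of $\eps$. If $r\le C_1\rho_{j+1}$, we apply \eqref{E:loss} to a cell $R$ of generation $j+1$ with $y\in E(R)$, and obtain $|\Pi_M(E(R))|\ge\rho_{j+1}^h\ge cr^h$.

If $r>C_1\rho_{j+1}$, take $R$ of generation $j$ with $y\in E(R)$. By \eqref{E:Hausd} and (b), $R\cap B(y,Cr)$ contains a disc of radius $cr$. Let $D$ be the concentric disc of half that radius. If $C_1$ is large, Lemma~\ref{L:split} shows that every coset through $D$ meets a child of $R$ whose footprint lies in the larger disc. There are at most $C(r/\rho_{j+1})^h$ such children. Applying \eqref{E:loss} to each of them, we find
\[
|\Pi_M(E_0\cap B(y,Cr))|\ge|D|-C\eps r^h\ge\tfrac12|D|
\]
when $\eps$ is small.
\end{proof}

\begin{lemma}\label{L:nonflat}
For $y\in E_0$ and $j\ge1$, the projection of $E_0\cap B(y,C\rho_j)$ to the first layer $\R^{2n}$ is not contained in the $c\rho_j$-neighborhood of any affine $n$-plane.
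\end{lemma}

\begin{proof}
Let $y\in E(R)$, with $R\subset W_t$ of generation $j-1$. By \eqref{E:Hausd} and (b), $R\cap B(y,C\rho_j)$ contains a disc whose radius is a large multiple of $\rho_j$. This disc contains the footprints of an even child and of an odd child. Their projections to $\R^{2n}$ contain $n$-cubes of side $\rho_j$, one in $\{x=te_1\}$ and one in $\{x=(t+\rho_j)e_1\}$. So they contain the vertices of an $(n+1)$-simplex of diameter at most $C\rho_j$ and volume at least $c\rho_j^{n+1}$. Such a simplex has width at least $c\rho_j$ in its affine span. By \eqref{E:Hausd}, its vertices are within $C\eps\rho_j$ of the projection of $E_0\cap B(y,C\rho_j)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:counter}]
By Lemmas~\ref{L:shadow} and~\ref{L:Eil}, the set $E_0$ satisfies (i) and (iii), and it satisfies (ii) for the subgroups $V_M$. The group $U(n)$ acts on $\H^n$ by graded automorphisms, transitively on the compact manifold of $n$-dimensional horizontal subgroups. Finitely many rotated copies of $\{V_M:|M|<1\}$ cover this manifold. The union $E$ of the corresponding copies of $E_0$ satisfies (i), (ii), (iii) and the conclusion of Lemma~\ref{L:nonflat}.

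Let $\Theta\colon\G\to\H^n$ be a surjective graded homomorphism, possibly the identity, and put $\widetilde E=\Theta^{-1}(E)$. By homogeneity,
\[
B(\Theta y,cr)\subset\Theta(B(y,r))\subset B(\Theta y,Cr).
\]
The kernel of $\Theta$ has homogeneous dimension $Q-2n-2$. Integrating its Haar measure on the fibers against $\HH^{n+2}\llcorner E$, we obtain a measure on $\widetilde E$ that gives mass comparable to $r^{Q-n}$ to $B(y,r)$, for $y\in\widetilde E$ and $r\le1$. Hence $\HH^{Q-n}\llcorner\widetilde E$ has the same property.

Suppose that $\HH^{Q-n}(\widetilde E\cap S)>0$ for a co-horizontal surface $S$ of codimension $n$. Let $y$ be a density point of $\widetilde E\cap S$ in $\widetilde E$, let $f$ define $S$ near $y$, and put $L=\nabla_{\mathrm H}f(y)$. By the measure bounds, every point of $\widetilde E\cap B(y,r)$ is within $o(r)$ of $S$. So \eqref{E:strict} gives
\[
\sup\{|L(w^1-y^1)|:w\in\widetilde E\cap B(y,r)\}=o(r).
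\]
Since $y\ker\Theta\subset\widetilde E$, the map $L$ vanishes on $\g_1\cap\ker\Theta$. Thus $L=L'\circ\Theta|_{\g_1}$, with $L'\colon\R^{2n}\to\R^n$ onto. The projection of $E\cap B(\Theta y,cr)$ to $\R^{2n}$ is then within $o(r)$ of a translate of $\ker L'$, which contradicts Lemma~\ref{L:nonflat}. So $\widetilde E$, and in particular $E$, is purely unrectifiable.

Finally, let $K$ be the intersection of $\widetilde E$ with a ball so large that countably many left translates of $K$ by elements of $\ker\Theta$ cover $\widetilde E$. If $\Theta$ is injective on $V$, then $\widetilde EV=\Theta^{-1}(E\,\Theta(V))$ has positive measure by (ii). Therefore $|KV|>0$, that is, $|\pi_V(K)|>0$.
\end{proof}

\section{Jet groups and groups of Heisenberg type}

It remains to check the algebraic hypotheses. Theorem~\ref{T:Heis} is the case $l=1$ of Corollary~\ref{C:examples}(i).

\begin{proof}[Proof of Corollary~\ref{C:examples}]
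(i) The Lie algebra of $J^l(\R^n)$ consists of the pairs $(a,f)$, where $a\in\R^n$ and $f$ is a polynomial on $\R^n$ of degree at most $l$, with
\[
[(a,f),(b,g)]=(0,\partial_ag-\partial_bf).
\]
The first layer consists of the pairs with $f$ homogeneous of degree $l$.

Suppose that the horizontal vectors $(a_i,f_i)$, $1\le i\le j$, commute, and that the $a_i$ are linearly independent. By Poincar\'e's lemma, $f_i=\partial_{a_i}F$ for a homogeneous polynomial $F$ of degree $l+1$. The horizontal vectors that commute with all of them are the pairs $(b,\partial_bF+g)$, where $b$ is arbitrary and $\partial_{a_i}g=0$ for all $i$. This space projects onto $\R^n$, and its dimension depends only on $j$. By induction, for $k\le n$, the random vectors $v_1,\dots,v_k$ almost surely have independent components in $\R^n$, and every commuting $k$-tuple with this property is regular.

Let $k<n$. Given a nonzero linear form $\lambda$ on $\R^n$, choose independent vectors $a_1,\dots,a_k\in\ker\lambda$ and $b\notin\ker\lambda$, and form the block
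\[
(a_1,0),\dots,(a_k,0),\ (b,\lambda^l),\ (a_1,0),\dots,(a_k,0).
\]
Take finitely many forms whose $l$-th powers span the homogeneous polynomials of degree $l$. Concatenate their blocks, and after each block insert $n$ vectors $(a,0)$ in general position. Any $k+1$ consecutive terms of the resulting sequence commute and have independent components in $\R^n$, and the sequence spans $\g_1$. So it is a $k$-chain, and Theorem~\ref{T:main} applies.

Let $k=n$. The map $\Theta(a,f)=(a,\partial_1^{l-1}f)$ is a graded homomorphism onto $J^1(\R^n)=\H^n$. It is injective on $\gamma_n$-a.e.\ $V$, because these subgroups project onto $\R^n$. By Theorem~\ref{T:counter}, the projection theorem fails.

(ii) In a group of Heisenberg type, $[v,\cdot]\colon\g_1\to\g_2$ is onto for every horizontal $v\ne0$. So all nonzero horizontal vectors are regular. If $\dim\g_1>2\dim\g_2$, then $Z(v,v')\ne\{0\}$ for all $v,v'$. Insert a nonzero vector of this space between any two consecutive vectors $v,v'$ of a basis of $\g_1$, and delete every term that is parallel to its predecessor. The result is a $1$-chain.

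Finally, let $\G$ be noncommutative, and either free or of rank at most three. Then there is $\lambda\in\g_2^*$ such that the form $\lambda([\cdot,\cdot])$ on $\g_1$ has rank two. Dividing by the kernel of this form, by $\ker\lambda$ and by the higher layers gives a graded homomorphism onto $\H^1$. It is injective on almost every horizontal line, and Theorem~\ref{T:counter} applies.
\end{proof}

\end{document}
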